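\documentclass[11pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Remark}[Theorem]{Remark}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\hol}{hol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ad}{Ad}
\newcommand{\St}{\mathrm{St}}
\newcommand{\MCG}{\mathrm{MCG}}
\newcommand{\kk}{\Bbbk}
\newcommand{\cV}{\mathcal V}
\newcommand{\cP}{\mathcal P}
\newcommand{\cA}{\mathcal A}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fn}{\mathfrak n}

\begin{document}

\title[Arithmeticity in non-semisimple combinatorial quantization]{Arithmeticity of Mapping Class Group Representations in Non-Semisimple Combinatorial Quantization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
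Let $\Sigma$ be a closed oriented surface of genus $g\geq3$ with $n\geq1$ marked points, coloured by the fundamental representation of the small quantum group $u_q(\mathfrak{sl}(2))$ at a root of unity of odd order $\ell\geq5$. We study the Lyubashenko representation of its mapping class group by combinatorial quantization. We decompose its projective part into irreducible representations and prove that on each of them, with at most one exception, the image is an arithmetic lattice of higher rank in a product of indefinite unitary groups. The point-pushing subgroup already has finite index in this lattice. We also find an explicit relation between the holonomy matrices. It shows that the representation is not faithful for $n=1$, although all Dehn twists have infinite order.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Sigma$ be a closed oriented surface of genus $g$ with $n$ marked points, and let $H$ be a finite-dimensional factorizable ribbon Hopf algebra. The algebra $\mathcal L_{g,n}(H)$ of Alekseev--Grosse--Schomerus and Buffenoir--Roche \cite{AGS,BR} is generated by the coefficients of the quantum holonomies along the loops of $\Sigma$. It gives projective representations of the mapping class group $\MCG(\Sigma)$ \cite{AS}. Faitg \cite{F1,F2} extended this construction to non-semisimple $H$ and recovered the representations of Lyubashenko and Majid \cite{LM,Ly}, which also come from a TQFT \cite{DGGPR}. For the torus and quantum $\mathfrak{sl}(2)$ they are known explicitly \cite{Ke,F1}. In higher genus one would like to know their kernels and their images.

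The question of the kernel is a main motivation of the non-semisimple theory. Dehn twists act with infinite order \cite{BCGP,DGGPR,MW}, so these representations have been regarded as candidates for being faithful, see \cite{BCGP,DM}. The image has mostly been studied in the semisimple theory. There it is Zariski dense in an arithmetic unitary group at prime level \cite{LW,DGS}, and the point-pushing subgroup has infinite image \cite{KS,FL}. Funar and Pitsch \cite{FP} ask whether such images are arithmetic or thin, that is, whether they have finite or infinite index. Arithmeticity is known for several representations on the homology of finite covers \cite{Lo,GLLM,V3}. To our knowledge it has not been proved for a quantum representation with infinite image in higher genus which does not reduce to these.

In this paper $H=u_q(\mathfrak{sl}(2))$, where $q$ has odd order $\ell$, and there are $n\geq1$ marked points coloured by the two-dimensional module $V$. The representation $\rho$ acts on the block space
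\[
Z=\Hom_H\big(\kk,(H^*)^{\otimes g}\otimes V^{\otimes n}\big),\qquad \kk=\mathbb Q(q).
\]
The morphisms which factor through a projective module form a subrepresentation $\cP\subset Z$. For the torus this is the span of the projective characters, studied in \cite[Section~6]{F1} and \cite{CQW}. The group $\mathrm{SL}_2$ acts on $Z$ through the quantum Frobenius map and commutes with $\rho$. Hence
\[
\cP=\bigoplus_{j\geq0}F_j\otimes E_j,
\]
where $F_j$ is the simple $\mathrm{SL}_2$-module of dimension $j+1$. We show that each non-zero $E_j$ is irreducible and has an invariant Hermitian form (Proposition~\ref{form}).

\begin{Theorem}\label{main}
Let $\ell\geq5$ be odd, $g\geq3$ and $n\geq1$. Assume that
\begin{equation}\label{range}
j\equiv n \pmod 2,\qquad 0\leq j\ell\leq n+2(g-2)(\ell-1).
\end{equation}
Then $E_j$ has Witt index at least $3\ell^{g-2}$, and the image of $\MCG(\Sigma)$ is an arithmetic subgroup of $\mathrm{PU}(E_j)$. So is the image of the point-pushing subgroup of any marked point. At most one non-zero $E_j$ does not satisfy \eqref{range}.
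\end{Theorem}

Here $\mathrm{PU}(E_j)$ is an algebraic group over $\mathbb Q(q+q^{-1})$. The image is thus an irreducible non-uniform lattice of higher rank, and in particular it has property (T). For $n=1$ the point-pushing subgroup is the fundamental group of the closed surface, and it acts by the holonomy matrices. As $g\to\infty$, the summands covered by the theorem make up a proportion of $Z$ which tends to $1$ (Section~\ref{scope}).

The proof starts from a parity phenomenon. Since $V$ has odd weight, the Steinberg part of the block space of a small subsurface containing one marked point is generated by vectors of top weight, and pushing the point along the boundary acts on it by a scalar. This forces intersecting loops to have commuting unipotent powers (Section~\ref{secRelation}). In Section~\ref{secSphere} we use such elements to prove arithmeticity for one sphere with six marked points. In Section~\ref{secArith} we embed this sphere in $\Sigma$ and obtain, by commutators, root subgroups with coefficients in the skein algebra of the rest of the surface. The general strategy of finding unipotent elements in a degenerate restriction and then generating a lattice by root subgroups is Venkataramana's \cite{V1,V3}.

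The main results are:
\begin{itemize}
\item[--] the arithmeticity of the image (Theorem~\ref{main}),
\item[--] an explicit non-trivial point-pushing map in the kernel of $\rho$ on the whole space $Z$, for all odd $\ell\geq3$, $g\geq2$ and $n\geq1$ (Theorem~\ref{relation}).
\end{itemize}
The marked point is essential. We do not decide faithfulness or arithmeticity when $n=0$.

\medskip
\textbf{Notations.} We put $q=e^{2\pi i/\ell}$, $q^{1/2}=q^{(\ell+1)/2}$ and $c_s=q^s+q^{-s}$ for $s\in\mathbb Z/\ell$. Vector spaces are finite-dimensional over $\kk$. Hermitian forms are non-degenerate and are written $\langle v,w\rangle=v^\dagger w$; they are linear in $w$. A subspace is \emph{isotropic} if the form vanishes on it.

\section{Some basic facts}

\subsection{The small quantum group}
We refer to \cite{Lu,An,Ke} for this subsection. The Hopf algebra $H$ has dimension $\ell^3$. It is contained in Lusztig's quantum group $U$ and is stable under the adjoint action of $U$. Modules over $U$ are of type $1$. Those on which $H$ acts trivially are the representations of $G=\mathrm{SL}_2$, and $F_j$ has highest weight $j\ell$. If $X$, $Y$ are $U$-modules, then $\Hom_H(X,Y)$ is a $G$-module.

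The simple $H$-modules $L(a)$, $0\leq a\leq\ell-1$, and their projective covers $P(a)$ extend to self-dual $U$-modules. We put $V=L(1)$ and $\St=L(\ell-1)=P(\ell-1)$. A projective $U$-module has the form
\[
X=\bigoplus_aP(a)\otimes m_a(X),
\]
where the $m_a(X)$ are $G$-modules. The highest weight of $P(a)\otimes F_j$ is $2\ell-2-a+j\ell$. Recall that $\St^{\otimes2}=\bigoplus_{a\text{ even}}P(a)$. The parity of the weights and the dimensions of the two highest weight spaces give, for $\ell\geq5$,
\begin{equation}\label{mult}
\begin{gathered}
m_{\ell-1}(\St^{\otimes2}\otimes V)=F_1,\qquad m_1(\St^{\otimes2}\otimes V)=\kk^2,\qquad m_{\ell-3}(\St^{\otimes2}\otimes V)=0,\\
m_1(\St^{\otimes3})=F_1,\qquad m_0(V\otimes\St^{\otimes3})=F_1,\qquad m_2(V\otimes\St^{\otimes3})=F_1^{\oplus3}.
\end{gathered}
\end{equation}

The Casimir element $C$ acts on $L(a)$ by $c_{a+1}$. Its minimal polynomial is
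\begin{equation}\label{minpol}
T_\ell(x)-2=(x-2)\prod_{s=1}^{(\ell-1)/2}(x-c_s)^2,\qquad\text{where }T_\ell(z+z^{-1})=z^\ell+z^{-\ell}.
\end{equation}
Its eigenspace for $2$ is the $\St$-isotypic part. For $a\leq\ell-2$, its nilpotent part acts on $P(a)$ as a non-zero map $P(a)\to L(a)\to P(a)$. Thus, if $X$ and $Y$ are projective and $C$ acts on $\Hom_H(\kk,X\otimes Y)$ through $X$, the image of its nilpotent part is
\begin{equation}\label{nilimage}
\bigoplus_{a\leq\ell-2}m_a(X)\otimes m_a(Y),
\end{equation}
and $C$ acts on the $a$-th summand by $c_{a+1}$.

We endow $H^*$ with the coadjoint action of $U$. By the PBW theorem, its character is $\ell$ times that of $\St^{\otimes2}$.

\begin{Lemma}\label{CG}
Let $r\geq1$ and $m\geq0$. Then $F_i$ occurs in $\Hom_H(\St,(H^*)^{\otimes r}\otimes V^{\otimes m})$ if and only if $i\equiv m\pmod2$ and $(i+1)\ell-1\leq m+2r(\ell-1)$. In that case its multiplicity is at least $\ell^r$.
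\end{Lemma}
\begin{proof}
The module $\St\otimes F_i$ is the Weyl module of weight $(i+1)\ell-1$, and it is a composition factor of no other Weyl module. The multiplicity is therefore $\ell^r$ times the classical Clebsch--Gordan multiplicity of this weight in $\St^{\otimes2r}\otimes V^{\otimes m}$.
\end{proof}

\subsection{Block spaces and holonomy}\label{secHol}
In this subsection and in Section~\ref{secProj} the marked points have colours $Y_1,\dots,Y_n\in\{V,\St\}$. Let $\Sigma^\circ$ be the complement of the marked points and of an open disk, and put
\[
\cV=(H^*)^{\otimes g}\otimes Y_1\otimes\dots\otimes Y_n,\qquad Z=\Hom_H(\kk,\cV).
\]
We use the following standard properties \cite{Ly,F2,F3,DGGPR}.
\begin{enumerate}
\item[(H1)] A $V$-coloured tangle $T\subset\Sigma^\circ\times[0,1]$ with $2k$ ends on the boundary defines a $U$-linear map $\hol(T)\colon V^{\otimes2k}\to\End(\cV)$, compatibly with stacking and skein relations. The images of these maps span $\End(\cV)$.
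\item[(H2)] The colour-preserving mapping classes of $\Sigma^\circ$ act projectively on $\cV$ by $U$-linear maps $\rho(f)$, and $\rho(f)\hol(T)\rho(f)^{-1}=\hol(f(T))$. On $Z$ this is Lyubashenko's representation of $\MCG(\Sigma)$.
\item[(H3)] Links and mapping classes supported in a subsurface with one boundary circle act on the corresponding tensor factors. The boundary loop acts on them by $C$ and the boundary twist by the ribbon twist. A motion of the marked points acts as the braid which it traces out. Links and mapping classes disjoint from the meridian of a handle are compatible with the maps $X^*\otimes X\to H^*$, and the meridian acts by $C$ on $X$.
\end{enumerate}
The last sentence of (H1) is the irreducibility of $\cV$ under $\mathcal L_{g,n}(H)$. It follows from the isomorphisms $\mathcal L_{1,0}(H)\cong\End(H^*)$ and $\mathcal L_{0,1}(H)\cong H$ of \cite{F1} and from the Alekseev isomorphism, because the coefficients of $V$ generate $H^*$.

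These properties are usually stated with $H$-linear maps. They are $U$-linear for the following reason. All the operators are composed of braidings, dualities, the structure maps of the coend $H^*$, and its integral. The structure maps are induced by those of the coend of $U$-modules, of which $H^*$ is a quotient. The integral spans a $G$-stable line, so it is $G$-invariant.

For a simple closed curve $\gamma$ we put $C_\gamma=\hol(\gamma)$. By (H2) and (H3) it is annihilated by \eqref{minpol}. We denote its nilpotent part by $\varepsilon_\gamma$, so that $\varepsilon_\gamma^2=0$.

Let $\gamma$, $\gamma'$ bound an annulus containing a single marked point, of colour $V$. The operator $z$ which pushes the point around the annulus can be oriented and normalized so that
\begin{equation}\label{CH}
z+z^{-1}=C_\gamma,\qquad qz+q^{-1}z^{-1}=C_{\gamma'}.
\end{equation}
This is the quantum Cayley--Hamilton identity: on $L(a)\otimes V$, $q$ times the double braiding has eigenvalues $q^{\pm(a+1)}$. Pushes along simple loops will always be normalized in this way. By \eqref{minpol} we have $z^\ell+z^{-\ell}=2$. Hence $\nu=z^\ell-1$ has square zero, and $z=q^s(1+\nu/\ell)$ on the generalized eigenspace for $q^s$. It follows that
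\begin{equation}\label{eps}
\ell\varepsilon_\gamma=(z-z^{-1})\nu,\qquad \ell\varepsilon_{\gamma'}=(qz-q^{-1}z^{-1})\nu.
\end{equation}

\begin{Lemma}\label{abelian}
Let $\delta$ be $\gamma$ or $\gamma'$. On a generalized eigenspace of $C_\delta$ with eigenvalue different from $2$, the conjugates of $z^\ell$ by operators commuting with $C_\delta$ commute with each other.
\end{Lemma}
\begin{proof}
By \eqref{eps}, each of them has the form $1+\varepsilon_\delta\varphi$ there, with $\varphi$ commuting with $\varepsilon_\delta$. We conclude since $\varepsilon_\delta^2=0$.
\end{proof}

\subsection{Unipotent elements of unitary groups}
Let $E$ be a Hermitian space of Witt index at least $2$. We call a subgroup of $\mathrm{GL}(E)$ \emph{large} if it contains an arithmetic subgroup of $\mathrm{SU}(E)$. For an isotropic subspace $J$, let $\fn(J)$ be the space of skew-adjoint operators which kill $J$ and map $J^\perp$ into $J$. If $J\subset J'$ are isotropic, then $\fn(J)+\fn(J')$ is a Lie algebra of nilpotent operators. We put
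\[
\xi(w,v)=wv^\dagger-vw^\dagger.
\]
If $v\ne0$ is isotropic, then $\fn(\kk v)=\{\xi(w,v)\mid w\in v^\perp\}$.

For a group $\Gamma$ of unitary similitudes, let $\fu(\Gamma)$ be the set of nilpotent skew-adjoint $A$ such that $\exp(mA)\in\Gamma$ for some integer $m\geq1$. It is stable under conjugation by $\Gamma$. By the Malcev correspondence, \emph{its intersection with any Lie algebra of nilpotent operators is a Lie algebra over $\mathbb Q$}. If $\Gamma$ is large, $\fu(\Gamma)$ contains all the nilpotent skew-adjoint operators. We need three classical theorems.
\begin{enumerate}
\item[(A)] If $v$, $v'$ are isotropic, $\langle v,v'\rangle\neq0$, and $\fu(\Gamma)$ contains $\fn(\kk v)$ and $\fn(\kk v')$, then $\Gamma$ is large \cite{Ra,V2}.
\item[(B)] A normal subgroup of an arithmetic subgroup of $\mathrm{SU}(E)$ is central or of finite index \cite{Ma}.
\item[(C)] An irreducible Lie subalgebra of $\mathfrak{sl}_d(\mathbb C)$ containing a matrix of rank one is $\mathfrak{sl}_d(\mathbb C)$ or is conjugate to $\mathfrak{sp}_d(\mathbb C)$ \cite{GQS}.
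\end{enumerate}
By (B), the commutator of two large groups is large. Also, a group which is normalized by a large group and contains a non-trivial unitary unipotent element is large.

We call an isotropic vector $v\neq0$ \emph{good} if $\xi(av,v)\in\fu(\Gamma)$ for all $a\in\kk$. Non-orthogonality generates an equivalence relation on the good vectors, and we call the spans of its classes the \emph{components}. The next lemma is a form of \cite[Theorem~3.5]{V1}.

\begin{Lemma}\label{criterion}
Assume that $\Gamma$ is irreducible, that $v$ is good, that $v$, $w$ span an isotropic plane, and that $\xi(aw,v)\in\fu(\Gamma)$ for all $a\in\kk$. Then $E$ is the orthogonal direct sum of the components, and $\Gamma$ permutes them. If there is only one component, then $\Gamma$ is large.
\end{Lemma}
\begin{proof}
The components are mutually orthogonal and permuted by $\Gamma$. They span $E$ by irreducibility, so their sum is direct.

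Assume that there is only one. Let $\mathfrak g$ be the Lie algebra of the Zariski closure of $\Gamma\cap\mathrm{SU}(E)$ in $\mathrm{SL}(E\otimes_\kk\mathbb C)$. It contains $uu^\dagger$ for every good $u$. A non-zero $\mathfrak g$-stable subspace contains every good vector which is not orthogonal to it, hence all the good vectors. Thus $\mathfrak g$ is irreducible. It contains $vv^\dagger$ and $wv^\dagger$, which have rank one and the same kernel but are not proportional. This is impossible in $\mathfrak{sp}$, so $\Gamma\cap\mathrm{SU}(E)$ is Zariski dense in $\mathrm{SL}$ by (C).

Let $h\in\Gamma\cap\mathrm{SU}(E)$ be such that $v'=hv$ is not orthogonal to $v$, and put
\[
w'=\langle v,hv\rangle\,hw-\langle v,hw\rangle\,hv.
\]
This vector is isotropic and orthogonal to $v$ and $v'$. Fix $b=-\bar b\neq0$. The operators $\xi(aw',v')\in\fn(\kk w')$ and $bvv^\dagger\in\fn(\kk w'+\kk v)$ belong to $\fu(\Gamma)$. Hence so does
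\[
[\xi(aw',v'),bvv^\dagger]=\xi(ab\langle v',v\rangle w',v),\qquad a\in\kk.
\]
If a linear form $\varphi$ vanishes on all the vectors $w'$, then $v^\dagger\wedge\varphi$ vanishes on $hv\wedge hw$ for a Zariski dense set of $h$, and so $\varphi\in\kk v^\dagger$. The $w'$ therefore span $v^\perp$, and $\fn(\kk v)\subset\fu(\Gamma)$. By conjugation $\fn(\kk v')\subset\fu(\Gamma)$, and (A) applies.
\end{proof}

\section{The projective part of the block space}\label{secProj}

Let $\Lambda\in H$ be a non-zero two-sided cointegral; it is central in $U$. By Higman's criterion, $\Lambda X$ is the space of invariants of $X$ which factor through a projective $H$-module. In particular $\cP=\Lambda\cV$.

\begin{Lemma}\label{FFT}
A $U$-linear endomorphism of $\cV$ which factors over $H$ through a projective module is a linear combination of holonomies of links. Consequently, links span $\End_G(\cP)$ and $\End_G(\Hom_H(\St,\cV))$.
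\end{Lemma}
\begin{proof}
By (H1), finitely many tangles give a $U$-linear surjection $T\to\End(\cV)$, where $T$ is a direct sum of modules $V^{\otimes2k}$. Then $\Lambda T\to\Lambda\End(\cV)$ is a surjection of $G$-modules, so it is surjective on $G$-invariants. An endomorphism as in the statement thus lifts to a $U$-invariant vector of $T$. The $U$-invariants of $V^{\otimes2k}$ are spanned by planar pairings, and these close up tangles into links.

For the last claim, write $\cV\cong(P(0)\otimes\cP)\oplus\cV'$ over $H$, with $\Lambda\cV'=0$. This shows that the restriction $\Lambda\End(\cV)\to\End(\cP)$ is surjective. It is $G$-equivariant, so we can take invariants. The argument for $\St$ is the same.
\end{proof}

\begin{Proposition}\label{form}
Let $E\ne0$ be the multiplicity space of some $F_j$ in $\cP$ or in $\Hom_H(\St,\cV)$.
\begin{enumerate}
\item There is a Hermitian form on $E$ for which all the $C_\gamma$ are self-adjoint.
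\item The $\rho(f)$ are unitary similitudes, and their images lie in an arithmetic subgroup of $\mathrm{PU}(E)$.
\item The point-pushing subgroup of a point of colour $V$ acts irreducibly on $E$, and the pushes normalized by \eqref{CH} are unitary.
\end{enumerate}
\end{Proposition}
\begin{proof}
By Lemma~\ref{FFT} and the skein relation, the multicurves span $\End(E)$. A multicurve is a product of commuting operators with eigenvalues among the $c_s$, so its trace is a real algebraic integer. For multicurves $\mu$, $\mu'$, resolving the crossings gives $\mu\mu'=\sum a_\kappa\kappa$ with $a_\kappa\in\mathbb Z[q]$. The mirror diagram gives $\mu'\mu=\sum\bar a_\kappa\kappa$. Hence $\tr(\mu\mu')$ is real.

Since the trace form is non-degenerate, $\sum a_\mu\mu=0$ on $E$ now implies $\sum\bar a_\mu\mu=0$. So there is an antilinear anti-involution $\dagger$ of $\End(E)$ fixing the multicurves. It is the adjunction for a Hermitian form, which proves (1).

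The $\mathbb Z[q]$-span of the multicurves is a ring with integral traces which spans $\End(E)$, so it is an order. Conjugation by $\rho(f)$ preserves this order and commutes with $\dagger$. This proves (2).

By \eqref{CH}, the span of the point-pushing subgroup contains every $C_\gamma$, so it is $\End(E)$. A normalized push has unipotent $\ell$-th power. Its similitude factor is thus a real $\ell$-th root of unity, and equals $1$.
\end{proof}

\section{A relation between the holonomy matrices}\label{secRelation}

\begin{Theorem}\label{relation}
Let $\ell\geq3$ be odd. Consider a one-holed torus in $\Sigma$ containing a single marked point, of colour $V$. Let $a$, $b$ be its standard loops based at this point, viewed as point-pushing maps, and let $d=[a,b]$. Then the conjugates of $d^\ell$ in $\langle a,b\rangle$ have commuting images under $\rho$. In particular
\[
\rho\big([d^\ell,\,ad^\ell a^{-1}]\big)=1,
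\]
and $\rho$ is not faithful on $Z$ if $g\geq2$.
\end{Theorem}
\begin{proof}
The group $\langle a,b\rangle$ acts on $V\otimes H^*$ and commutes with $C_\beta$, where $\beta$ is the boundary of the torus. The loop $d$ acts by the double braiding $z$ or its inverse, up to a scalar. On the generalized eigenspaces of $C_\beta$ with eigenvalue different from $2$, we apply Lemma~\ref{abelian}.

By Lemma~\ref{CG}, the remaining eigenspace is a sum of copies of $\St\otimes F_1$. It is generated over $U$ by vectors of weight $2\ell-1$, which is the top weight of $V\otimes H^*$. On such vectors only the Cartan part of the $R$-matrix contributes, and it acts by a scalar. Since $z$ is $U$-linear, it is a scalar on the whole eigenspace. This proves the relation.

If $g\geq2$, then $a$ and $b$ generate a free subgroup of $\MCG(\Sigma)$ by the Birman exact sequence, so the commutator is non-trivial.
\end{proof}

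\begin{Remark}
For $n=1$, $g\geq3$ and $\ell\geq5$, every non-trivial Dehn twist has infinite order on $Z$. For a separating curve, the modules $(H^*)^{\otimes r}$ and $V\otimes(H^*)^{\otimes(g-r)}$ of the two sides have a common $H$-summand, namely $P(0)$ if $g-r\geq2$ and $P(1)$ if $g-r=1$. The ribbon twist is not semisimple on it. For a non-separating curve, the push along a meridian has infinite order by Section~\ref{secSector}. It is the quotient of two commuting and conjugate Dehn twists.
\end{Remark}

\section{The sphere with five Steinberg points}\label{secSphere}

From now on $\ell\geq5$. In this section the surface is a sphere with five points of colour $\St$ and one point of colour $V$, and
\[
\cV=\St^{\otimes2}\otimes V\otimes\St^{\otimes3}.
\]
This module is projective and its weights are odd and at most $5\ell-4$. So $P(0)\otimes F_j$ can occur in it only for $j=1$, and $Z=\cP=F_1\otimes W$ for a Hermitian space $W$. Let $x_1,\dots,x_5$ be the pushes around the Steinberg points. By \eqref{CH}, $(x_i-1)^2=0$.

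\begin{Proposition}\label{sphere}
Each $x_i-1$ has rank at least $3$ on $W$, so $W$ has Witt index at least $3$. The group generated by $x_1,\dots,x_5$ is large.
\end{Proposition}

Let $\Gamma$ be the group of scalar multiples of the operators $\rho(f)$ on $W$, and put $\fu=\fu(\Gamma)$.

\subsection{The eigenspaces of a push}
Let $\alpha$ surround the first two Steinberg points, and let $\beta$ surround these and the point of colour $V$. Let $z$ be the push between them, so that
\[
z+z^{-1}=C_\alpha,\qquad y+y^{-1}=C_\beta,\qquad\text{where }y=qz.
\]
Put $\nu=z^\ell-1$. The generalized eigenspaces $W^s$ of $z$ for $q^s$, $s\in\mathbb Z/\ell$, are mutually orthogonal. On $W^s$ the eigenvalue of $C_\alpha$ is $c_s$ and that of $C_\beta$ is $c_{s+1}$.

The group $\langle x_1,x_2\rangle$ commutes with $C_\beta$, and $\Pi'=\langle x_3,x_4,x_5\rangle$ commutes with $C_\alpha$. We choose $x_1$, $x_2$ so that $y$ is proportional to $x_1x_2$, and we put $\eta=x_1-1$.

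\begin{Lemma}\label{chain}\leavevmode
\begin{enumerate}
\item We have $\nu W^{-1}=0$. The subspace $\nu W$ is isotropic and stable under $x_1$. The subspace $J=\bigoplus_{s\neq0}\nu W^s$ is stable under $\Pi'$.
\item The operator $\eta$ is injective on each $\nu W^s$.
\item The spaces $\nu W^1=\kk v_0$ and $\nu W^{-3}=\kk v_1$ are lines, and $\dim\nu W^3=2$. The group $\Pi'$ preserves $\kk v_0$ and acts irreducibly on $K=\nu W^3\oplus\nu W^{-3}$.
\end{enumerate}
\end{Lemma}
\begin{proof}
The space $W^{-1}$ is the eigenspace of $C_\beta$ for $2$. It is non-zero because $\St$ is a summand of both $\St^{\otimes2}\otimes V$ and $\St^{\otimes3}$. The operators $x_1$, $x_2$, $y$ act on it through $m_{\ell-1}(\St^{\otimes2}\otimes V)=F_1$ and commute with $G$. So they are scalars there, and hence equal to $1$. This gives $\nu W^{-1}=0$, and also $y=x_1x_2$ on $W$.

The operator $\nu$ is skew-adjoint with square zero, so $\nu W$ is isotropic. By \eqref{eps}, $\nu W=\varepsilon_\beta W$ and $J=\varepsilon_\alpha W$. This proves (1).

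Let $u\in\nu W^s$ with $s\neq-1$. Then $yu=q^{s+1}u$. If $x_1u=u$, we get $x_2u=q^{s+1}u$, and $u=0$ because $x_2$ is unipotent. This proves (2).

By \eqref{mult} and \eqref{nilimage}, the parts of $\varepsilon_\alpha W$ with eigenvalues $c_1$ and $c_3$ have dimensions $1$ and $3$. The part of $\varepsilon_\beta W$ with eigenvalue $c_2$ has dimension $2$. These three spaces are $\nu W^1$, $K$ and $\nu W^1\oplus\nu W^{-3}$, which gives the dimensions in (3). Moreover, $K$ is the multiplicity space of $P(2)\otimes F_1$ in $V\otimes\St^{\otimes3}$. By Lemma~\ref{FFT} and \eqref{CH}, the group $\Pi'$ spans $\End_U(V\otimes\St^{\otimes3})$, so it is irreducible on $K$.
\end{proof}

\subsection{Construction of root elements}
For an operator $A$ on $W$, we denote by $A_{t,s}\colon W^s\to W^t$ its blocks.

\begin{Lemma}\label{root}
We have $\xi(u,v_0)\in\fu$ for all $u\in K$.
\end{Lemma}
\begin{proof}
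\emph{Step 1.} We have $\nu\in\fu$ because $z^\ell=\exp\nu$. Put
\[
A'=x_1\nu x_1^{-1},\qquad A=zA'z^{-1}-A'.
\]
Both terms of $A$ are skew-adjoint with image in $\nu W$, so they lie in $\fn(\nu W)$. Hence $A\in\fu$. The operator $A'$ commutes with $C_\beta$, and $A_{t,s}=(q^{t-s}-1)A'_{t,s}$. Therefore $A_{t,s}=0$ unless $t+s=-2$. In such a block at least one of $s$, $t$ is non-zero. So $A$ is a sum of operators $\xi(w,v)$ with $v\in J$ and $w\in\nu W\subset J^\perp$, and $A\in\fn(J)$.

We claim that $A_{-3,1}\neq0$. On $W^1\oplus W^{-3}$, equation \eqref{eps} gives
\[
A'=\ell\,x_1(y-y^{-1})^{-1}x_1^{-1}\,\varepsilon_\beta.
\]
If $A'_{-3,1}=0$, then $x_1(y-y^{-1})^{-1}x_1^{-1}$ preserves the line $\varepsilon_\beta W^1=\kk v_0$. On the plane $\kk v_0\oplus\kk v_1$ this operator has two distinct eigenvalues, with eigenvectors $x_1v_0$ and $x_1v_1$. Since $A'$ is skew-adjoint, we also have $A'_{1,-3}=0$, so it preserves $\kk v_1$ as well. Then $x_1$ permutes the two lines $\kk v_0$, $\kk v_1$. Being unipotent, it fixes $v_0$, contrary to Lemma~\ref{chain}(2). Thus $A_{-3,1}$ is a non-zero multiple of $v_1v_0^\dagger$.

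\emph{Step 2.} By Lemma~\ref{chain}(3), there is $h\in\Pi'$ such that $hv_1$ has a non-zero component in $\nu W^3$. Put $B=hAh^{-1}\in\fu\cap\fn(J)$. Since $h$ preserves each $W^s+W^{-s}$,
\begin{equation}\label{support}
B_{t,s}=0\quad\text{unless}\quad t-s=\pm2\ \text{ or }\ t+s=\pm2.
\end{equation}
As $\ell\geq5$, the only pair $(\pm3,\pm1)$ with sum $-2$ is $(-3,1)$. Since $hv_0\in\kk v_0$, we get $B_{3,1}=u_0v_0^\dagger$ for some non-zero $u_0\in\nu W^3$.

\emph{Step 3.} We now isolate this block. The ribbon twist acts on $L(s-1)$ by $q^{\pm(s^2-1)/2}$. So a suitable multiple $\tau$ of the Dehn twist about $\alpha$, or of its inverse, has the single eigenvalue $q^{s^2/2}$ on $W^s$. The $\mathbb Q$-vector space $\fu\cap\fn(J)$ is stable under $\Ad z$ and $\Ad\tau$, hence under their semisimple parts. These define an action of $(\mathbb Z/\ell)^2$, in which the block $(t,s)$ has the character
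\[
\chi_{t,s}=\big(t-s,\,(t^2-s^2)/2\big)\in(\mathbb Z/\ell)^2.
\]
The Galois conjugates of $\chi_{3,1}=(2,4)$ are the characters $(2r,4r)$ with $r$ invertible. The equation $\chi_{t,s}=(2r,4r)$ means that $t-s=2r$ and $t+s=4$. Since $4\neq\pm2$ in $\mathbb Z/\ell$, the only solutions allowed by \eqref{support} are $(3,1)$ and $(1,3)$.

The simple factor of $\mathbb Q[(\mathbb Z/\ell)^2]$ attached to this Galois orbit is identified with $\kk$ by $\chi_{3,1}$. Its element $a$ sends $B$ to
\[
aB_{3,1}+\bar aB_{1,3}=\xi(au_0,v_0).
\]
Hence $\xi(au_0,v_0)\in\fu$ for all $a\in\kk$. We conjugate by $\Pi'$ and add in $\fn(\kk v_0)$. The lemma then follows from Lemma~\ref{chain}(3).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{sphere}]
The operator $\eta$ is injective on $\nu W^1$ and on $\nu W^3$. The two images lie in $\nu W$, and in distinct generalized eigenspaces of $C_\beta$ because $c_2\neq c_4$. So $\eta$ has rank at least $3$. The same holds for all the $x_i-1$, by permuting the Steinberg points. Their images are isotropic because they are skew-adjoint with square zero.

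Let $u\in K$. In the $x_1$-stable space $\fu\cap\fn(\nu W)$ we have
\[
(\Ad x_1-1)^2\,\xi(u,v_0)=2\,\xi(\eta u,\eta v_0).
\]
Put $v=\eta v_0$ and $w=\eta u_0$; they span an isotropic plane. On $\kk v_0\oplus\kk v_1$ the operator $\eta$ has rank one, so $\eta v_1$ is a non-zero multiple of $v$. Taking $u\in\kk v_1$ shows that $v$ is good. Taking $u\in\kk u_0$ shows that $\xi(aw,v)\in\fu$ for all $a$.

We can now apply Lemma~\ref{criterion}. A unipotent operator which permutes finitely many subspaces preserves each of them. So the $x_i$ preserve each component, and there is only one by Proposition~\ref{form}(3). Thus $\Gamma$ is large. It normalizes the group generated by the $x_i$ and the scalars, which is therefore large, and so is the commutator subgroup of that group.
\end{proof}

\section{Arithmeticity}\label{secArith}

We return to the setting of Theorem~\ref{main} and put $E=E_j$. We fix a marked point $p$ and order the factors as
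\[
\cV=H^*\otimes H^*\otimes V\otimes X,\qquad X=(H^*)^{\otimes(g-2)}\otimes V^{\otimes(n-1)},
\]
where the displayed $V$ is the colour of $p$. Let $\Sigma_X$ be the subsurface corresponding to $X$. Let $\Gamma$ be the group of scalar multiples of the $\rho(f)$ on $E$, and put $\fu=\fu(\Gamma)$.

\subsection{The Steinberg sector}\label{secSector}
Cut $\Sigma$ along the meridians of the first two handles and along $\partial\Sigma_X$. The piece containing $p$ is a five-holed sphere $Y$, with boundary circles $\delta_1,\dots,\delta_5$. Let $D\subset E$ be the subspace on which all the $C_{\delta_i}$ equal $2$. It is non-degenerate, since these operators are self-adjoint. By (H3),
\[
D=W\otimes M,\qquad M=\Hom_G(F_j,F_1\otimes Z_X),\qquad Z_X=\Hom_H(\St,X).
\]
Links and pushes in $Y$ act on $W$ as in Section~\ref{secSphere}, and links in $\Sigma_X$ act on $M$. The multicurves of $Y$ span $\End(W)$ and are self-adjoint, so the form on $D$ is the product of the form on $W$ with a Hermitian form on $M$.

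The space $M$ is the sum of the multiplicity spaces of $F_{j-1}$ and $F_{j+1}$ in $Z_X$. They are orthogonal: by Lemma~\ref{FFT} and Proposition~\ref{form}, those which are non-zero are non-isomorphic simple modules for the links in $\Sigma_X$, each isomorphic to its Hermitian dual. By \eqref{range} and Lemma~\ref{CG}, one of them has dimension at least $\ell^{g-2}$; take $F_{j-1}$ if $j\geq1$ and $F_1$ if $j=0$. We call it $M'$. In particular, $E$ has Witt index at least $3\ell^{g-2}$.

\begin{Lemma}\label{pure}
Let $A$ be a nilpotent skew-adjoint operator on $W$. Then $A\otimes1$, extended by zero on $D^\perp$, belongs to $\fu$.
\end{Lemma}
\begin{proof}
Let $x_i\in\Gamma$ be the push of $p$ around $\delta_i$, and let $N_i$ be the normal closure of $x_i^\ell$ in $\langle x_1,\dots,x_5\rangle$. Put
\[
N=[N_1,[N_2,[N_3,[N_4,N_5]]]].
\]
By Proposition~\ref{sphere} and (B), the groups $N_i$, $N$ and $[N,N]$ have large images in $\mathrm{GL}(W)$.

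The space $D^\perp$ is the sum of the generalized eigenspaces of the $C_{\delta_i}$ with eigenvalue different from $2$. On each of them the corresponding $N_i$ is abelian, by Lemma~\ref{abelian}. Since $N\subset N_i$ for all $i$, the group $[N,N]$ acts trivially on $D^\perp$.
\end{proof}

\subsection{Root elements with coefficients in the skein algebra}
For $w\in W$, define $\iota_w\colon M\to E$ by $\iota_w(m)=w\otimes m$. For linear maps $\varphi,\psi\colon M\to E$ we again write $\xi(\varphi,\psi)=\varphi\psi^\dagger-\psi\varphi^\dagger$. Lemma~\ref{pure} shows that $\xi(\iota_w,\iota_v)\in\fu$ whenever $v$ is isotropic and $w\perp v$.

Let $\delta_5=\partial\Sigma_X$, and let $\theta=x_5-1$, acting on $W$. Its image $I$ is isotropic, of dimension at least $3$. Choose $w_0\in W$ with $\langle w_0,\theta w_0\rangle\neq0$, and linearly independent vectors $u,v\in I\cap w_0^\perp$.

\begin{Lemma}\label{coefficient}
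For every simple closed curve $\gamma$ in $\Sigma_X$, we have $\xi(\iota_uC_\gamma^2,\iota_v)\in\fu$.
\end{Lemma}
\begin{proof}
Join $p$ to $\gamma$ by an arc entering $\Sigma_X$ through $\delta_5$. Let $h$ be the resulting push of $p$ around $\gamma$, in either direction. It is unitary, it acts as a $U$-linear endomorphism of $V\otimes X$, and $h+h^{-1}=C_\gamma$. The algebra $\End_H(V\otimes\St)=\End_H(P(\ell-2))$ has basis $1$, $\theta$. So the compression of $h$ to $D$ is
\begin{equation}\label{compress}
1\otimes b+\theta\otimes b',\qquad b,b'\in\End_G(Z_X).
\end{equation}
The partial quantum trace over $V$ closes the braid $h$ into the loop $\gamma$, up to a framing factor. Applying it to \eqref{compress} gives
\begin{equation}\label{span}
C_\gamma|_M\in\kk b+\kk b'.
\end{equation}

Let $w,w'\in\{u,v\}^\perp$. Since $\theta v=0$ and $u\perp I$, formula \eqref{compress} shows that
\[
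\iota_u^\dagger h\iota_v=\iota_u^\dagger h\iota_w=\iota_{w'}^\dagger h\iota_v=0.
\]
Hence $J'=\iota_uM+h\iota_vM$ is isotropic, and $\fn(J')$ contains the two elements
\[
h\,\xi(\iota_w,\iota_v)\,h^{-1}=\xi(h\iota_w,h\iota_v),\qquad \xi(\iota_{w'},\iota_u)
\]
of $\fu$. Their bracket is
\begin{equation}\label{bracket}
\xi(\iota_ua,h\iota_v),\qquad\text{where}\quad a=\iota_{w'}^\dagger h\iota_w=\langle w',w\rangle b+\langle w',\theta w\rangle b'.
\end{equation}
Taking $w\in I$ outside $\kk u+\kk v$ and a suitable $w'$, we obtain any $a\in\kk b$. Taking $w=w_0$ and $w'\in\kk w_0$, we obtain any coefficient of $b'$. All the elements \eqref{bracket} lie in $\fn(\iota_uM)$, so we may add them. By \eqref{span},
\[
\xi(\iota_uC_\gamma,h\iota_v)\in\fu\cap\fn(\iota_uM).
\]
The same holds with $h^{-1}$ in place of $h$. Since $(h+h^{-1})\iota_v=\iota_vC_\gamma$ and $C_\gamma$ is self-adjoint, the sum of these two elements is $\xi(\iota_uC_\gamma^2,\iota_v)$.
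\end{proof}

\begin{Proposition}\label{rankone}
For every non-zero $m\in M'$, the vector $v\otimes m$ is good, and $\xi(a\,u\otimes m,v\otimes m)\in\fu$ for all $a\in\kk$.
\end{Proposition}
\begin{proof}
Complete $e_1=u$, $e_2=v$ to three mutually orthogonal hyperbolic pairs $(e_i,e_{-i})$ in $W$, $i=1,2,3$. For indices with $|i|\neq|k|$ and $a\in\End(M)$, put
\[
R_{ik}(a)=\xi(\iota_{e_i}a,\iota_{e_k}),\qquad \cA_{ik}=\{a\mid R_{ik}(a)\in\fu\}.
\]
Each $\cA_{ik}$ is a $\mathbb Q$-vector space, and it contains $\kk$ by Lemma~\ref{pure}. If $|i|$, $|k|$, $|r|$ are distinct, then
\[
[R_{ik}(a),R_{-k,r}(a')]=R_{ir}(aa'),\qquad [R_{ik}(a),R_{-k,i}(1)]=\iota_{e_i}(a-a^\dagger)\iota_{e_i}^\dagger.
\]
Each bracket takes place in a Lie algebra of nilpotent operators. Thus $\cA_{ik}\cA_{-k,r}\subset\cA_{ir}$. With $a=1$ or $a'=1$, this allows us to replace either index by plus or minus the unused one. So all the $\cA_{ik}$ are equal to a single $\kk$-algebra $\cA$.

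By Lemma~\ref{coefficient}, $\cA$ contains $C_\gamma^2$ for every simple closed curve $\gamma$ in $\Sigma_X$. Since $T_\ell$ is an odd polynomial and $T_\ell(C_\gamma)=2$, the operator $C_\gamma$ is a polynomial in $C_\gamma^2$. So $\cA$ contains all the links in $\Sigma_X$, and hence $\End(M')$ by Lemma~\ref{FFT}. The proposition follows by taking the scalar multiples of $mm^\dagger$ in $R_{12}$, and in the second bracket with $i=2$.
\end{proof}

\subsection{End of the proof of Theorem~\ref{main}}
By Propositions~\ref{form} and~\ref{rankone}, Lemma~\ref{criterion} applies to $\Gamma$. We must show that there is only one component.

The vectors $v'\otimes m$ are good for all non-zero $m\in M'$ and all $v'$ in the orbit of $v$ under $\langle x_1,\dots,x_5\rangle$. Since this group is large, they span $W\otimes M'$, and any two of them are non-orthogonal to a third. So $W\otimes M'$ lies in one component $E'$. Distinct components are orthogonal. Hence an element of $\Gamma$ whose compression to $W\otimes M'$ is non-zero preserves $E'$. This applies to the following elements.
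\begin{itemize}
\item[--] The pushes of $p$ in $Y$, which preserve $W\otimes M'$. They include the pushes along the meridians of the first two handles.
\item[--] The pushes $h$ of Lemma~\ref{coefficient}. Their compressions are non-zero by \eqref{compress} and \eqref{span}, because $C_\gamma$ is invertible.
\item[--] The mapping classes which exchange the meridian and the longitude of one of the first two handles.
\end{itemize}

Let us justify the last case. Such a mapping class acts on one factor $H^*$ by the Lyubashenko--Majid transform $\mathcal S$. On invariants, $\mathcal S$ is the composite of the Drinfeld map and the inverse of the Radford map, see \cite[Section~5.4]{F1}. Let $\chi\in\St^*\otimes\St\subset H^*$ be the quantum character of $\St$. Its Drinfeld image acts on $\St$ by $\ell$, and its Radford image is a non-zero multiple of the central idempotent of $\St$. So the compression of $\mathcal S$ to $\St^*\otimes\St$ multiplies $\chi$ by a non-zero scalar. By \eqref{mult}, $\Hom_H(\kk,V\otimes\St^{\otimes3})\neq0$, so $W$ contains a non-zero vector with $\chi$ in the place of that handle. The compression of $\mathcal S$ to $D$ is therefore $\sigma\otimes1$ with $\sigma\neq0$.

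Conjugating the pushes along the two meridians, we see that the pushes along the two longitudes also preserve $E'$. So $E'$ is stable under a generating set of the point-pushing subgroup of $p$. By Proposition~\ref{form}(3), $E'=E$. Thus $\Gamma$ is large, and by Proposition~\ref{form}(2) its image in $\mathrm{PU}(E)$ is arithmetic.

The point-pushing subgroup is normal in the stabilizer of $p$, which has finite index in $\MCG(\Sigma)$. It contains the non-trivial unipotent element $x_1^\ell$. Hence its image is arithmetic too, by (B).

Finally, suppose that $E_i\neq0$. Then $i\equiv n\pmod2$. The cointegral $\Lambda$ has weight zero and has the $(\ell-1)$-th power of the raising operator as a right factor. So $i\ell+2(\ell-1)$ is a weight of $\cV$, and $i\ell\leq n+2(g-1)(\ell-1)$. This exceeds the bound in \eqref{range} by less than $2\ell$, which leaves at most one further value of $i$. \qed

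\subsection{The remaining part of the block space}\label{scope}
Theorem~\ref{main} says nothing about the exceptional summand of $\cP$, nor about $Z/\cP$. Both are small when $\ell$ and $n$ are fixed and $g\to\infty$. Indeed, $\St^{\otimes3}$ is a free $H$-module of rank one, so $\dim W=\ell^2$ and $\dim Z_X=\ell^{-2}\dim X$. The summands satisfying \eqref{range} contain $F_1\otimes W\otimes Z_X$, so their total dimension is at least $2^n\ell^{3g-6}$. On the other hand, $\St^{\oplus\ell}$ is a direct summand of $H^*$, and therefore
\[
\dim Z/\cP\leq2^n(\ell^3-\ell^2)^g.
\]
The exceptional $E_i$ embeds in a weight space of $\cV$ at bounded distance from the top weight. So $\dim(F_i\otimes E_i)$ is at most $\ell^g$ times a polynomial in $g$.

The relations used here all come from the odd weight of $V$, and $H^*$ has only even weights. We do not know whether, for large $\ell$, the representations of closed surfaces without marked points have arithmetic image or are faithful.

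\begin{thebibliography}{DGGPR}
\bibitem[AGS]{AGS} Alekseev A.Yu., Grosse H., Schomerus V., Combinatorial quantization of the Hamiltonian Chern--Simons theory I, \emph{Comm. Math. Phys.} \textbf{172} (1995).
\bibitem[AS]{AS} Alekseev A.Yu., Schomerus V., Representation theory of Chern--Simons observables, \emph{Duke Math. J.} \textbf{85} (1996).
\bibitem[An]{An} Andersen H.H., Tensor products of quantized tilting modules, \emph{Comm. Math. Phys.} \textbf{149} (1992).
\bibitem[BCGP]{BCGP} Blanchet C., Costantino F., Geer N., Patureau-Mirand B., Non semi-simple TQFTs, Reidemeister torsion and Kashaev's invariants, arXiv:1404.7289.
\bibitem[BR]{BR} Buffenoir E., Roche Ph., Two dimensional lattice gauge theory based on a quantum group, \emph{Comm. Math. Phys.} \textbf{170} (1995).
\bibitem[CQW]{CQW} Chang L., Qi Y., Wang Y., The Higman ideal as a Weil representation, arXiv:2612.49939.
\bibitem[DGGPR]{DGGPR} De Renzi M., Gainutdinov A.M., Geer N., Patureau-Mirand B., Runkel I., Mapping class group representations from non-semisimple TQFTs, arXiv:2010.14852.
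\bibitem[DM]{DM} De Renzi M., Martel J., Homological construction of quantum representations of mapping class groups, arXiv:2212.10940.
\bibitem[DGS]{DGS} Detcherry R., Godfard P., Santharoubane R., On the density and surjectivity of $\mathrm{SO}(3)$-Witten--Reshetikhin--Turaev quantum representations, arXiv:2607.09633.
\bibitem[F1]{F1} Faitg M., Modular group representations in combinatorial quantization with non-semisimple Hopf algebras, \emph{SIGMA} \textbf{15} (2019), 077, arXiv:1805.00924.
\bibitem[F2]{F2} Faitg M., Projective representations of mapping class groups in combinatorial quantization, arXiv:1812.00446.
\bibitem[F3]{F3} Faitg M., Holonomy and (stated) skein algebras in combinatorial quantization, arXiv:2003.08992.
\bibitem[FL]{FL} Funar L., Lochak P., Profinite completions of Burnside-type quotients of surface groups, arXiv:1702.07866.
\bibitem[FP]{FP} Funar L., Pitsch W., Images of quantum representations of mapping class groups and Dupont--Guichardet--Wigner quasi-homomorphisms, arXiv:1209.0302.
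\bibitem[GLLM]{GLLM} Grunewald F., Larsen M., Lubotzky A., Malestein J., Arithmetic quotients of the mapping class group, \emph{Geom. Funct. Anal.} \textbf{25} (2015).
\bibitem[GQS]{GQS} Guillemin V., Quillen D., Sternberg S., The classification of the irreducible complex algebras of infinite type, \emph{J. Analyse Math.} \textbf{18} (1967).
\bibitem[Ke]{Ke} Kerler T., Mapping class group actions on quantum doubles, \emph{Comm. Math. Phys.} \textbf{168} (1995).
\bibitem[KS]{KS} Koberda T., Santharoubane R., Quotients of surface groups and homology of finite covers via quantum representations, \emph{Invent. Math.} \textbf{206} (2016).
\bibitem[LW]{LW} Larsen M., Wang Z., Density of the $\mathrm{SO}(3)$ TQFT representation of mapping class groups, \emph{Comm. Math. Phys.} \textbf{260} (2005).
\bibitem[Lo]{Lo} Looijenga E., Prym representations of mapping class groups, \emph{Geom. Dedicata} \textbf{64} (1997).
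\bibitem[Lu]{Lu} Lusztig G., \emph{Introduction to quantum groups}, Birkh\"auser, 1993.
\bibitem[Ly]{Ly} Lyubashenko V., Invariants of 3-manifolds and projective representations of mapping class groups via quantum groups at roots of unity, \emph{Comm. Math. Phys.} \textbf{172} (1995).
\bibitem[LM]{LM} Lyubashenko V., Majid S., Braided groups and quantum Fourier transform, \emph{J. Algebra} \textbf{166} (1994).
\bibitem[Ma]{Ma} Margulis G.A., \emph{Discrete subgroups of semisimple Lie groups}, Springer, 1991.
\bibitem[Ra]{Ra} Raghunathan M.S., A note on generators for arithmetic subgroups of algebraic groups, \emph{Pacific J. Math.} \textbf{152} (1992).
\bibitem[V1]{V1} Venkataramana T.N., On Zariski dense subgroups of arithmetic groups, \emph{J. Algebra} \textbf{108} (1987).
\bibitem[V2]{V2} Venkataramana T.N., On systems of generators of arithmetic subgroups of higher rank groups, \emph{Pacific J. Math.} \textbf{166} (1994).
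\bibitem[V3]{V3} Venkataramana T.N., Image of the Burau representation at $d$-th roots of unity, \emph{Ann. of Math.} \textbf{179} (2014).
\end{thebibliography}

\end{document}
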